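\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\stHom}{\underline{\mathrm{Hom}}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\stEnd}{\underline{\mathrm{End}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DPic}{\mathrm{DPic}}
\newcommand{\rmod}{\mbox{mod-}}
\newcommand{\stmod}{\mbox{\underline{mod}-}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Lten}{\otimes^{\mathbf{L}}}

\newtheorem{therm}{Theorem}[section]
\newtheorem{defin}[therm]{Definition}
\newtheorem{propos}[therm]{Proposition}
\newtheorem{lemma}[therm]{Lemma}
\newtheorem{coro}[therm]{Corollary}

\begin{document}

\title{Stable equivalence of symmetric algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over any field, no algorithm decides whether two finite-dimensional symmetric algebras have equivalent stable module categories. The same holds for stable equivalence of Morita type and for singular equivalence. The algebras involved are trivial extensions of triangular algebras with structure constants $0$ and $1$, and the equivalences between them are produced by mutation. To exclude all other stable equivalences, including those not assumed to be triangulated, we follow the images of the simple modules. These can be graded with respect to any locally indicable group grading the algebra, which allows us to carry nonabelian gradings across a stable equivalence. In this way the stable category detects a subgroup of $\GL_4(\Z)$ in which we encode a word problem.
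\end{abstract}

\maketitle

\section{Introduction}

Since the work of Auslander and Reiten \cite{AR}, a basic problem about stable equivalence has been to tell when two given algebras are stably equivalent. There are good answers for special classes. Asashiba has classified the representation-finite self-injective algebras \cite{Asa}, and Li, Chen, Liu and Xing have recently classified Brauer graph algebras up to stable equivalence of Morita type \cite{LCLX}; see also \cite{CX} for quadratic monomial algebras. Steps towards a general Morita theory have been taken by Rickard and Rouquier \cite{RR} and by Koenig and Liu \cite{KL}. These results leave open whether there is any effective criterion in general. The purpose of this article is to prove the following (Theorem 6.1 and Corollary 6.2):
{\it Over any field, there is no algorithm which decides, from their multiplication tables, whether two finite-dimensional symmetric algebras are stably equivalent.}

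The closest undecidability theorem in the literature appears to be that of Manolescu and Rozenblyum \cite{MR}, on quasi-isomorphism and derived Morita equivalence of semifree dg algebras. Those algebras are infinite-dimensional, and a group presentation can be written directly into their differentials. Ours are finite rings when the field is finite, so the undecidability has to come from the equivalences themselves.

Our strategy is taken from Dugas's study of tilting mutation \cite{Dug1}. He describes the effect of a mutation on an algebra combinatorially, and he studies the resulting stable equivalence through the images of the simple modules, regarded as a system of orthogonal bricks from which further objects are built by approximation triangles. We use the first idea to construct equivalences. In Section 2 we compute two tilting mutations of a $9$-dimensional algebra. Each returns the same algebra but changes its gradings by an elementary matrix. In Section 3 we use the resulting bimodules to build a {\it ladder algebra} from a sequence of words, and in Section 4 we determine how mutation changes those words. The latter calculation adapts the mutations of Bondal \cite{Bon} and Seidel's treatment of directed categories \cite{Sei} to a setting with coefficients.

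The main difficulty is to show that no unintended stable equivalences exist. A stable equivalence need not lift to the derived category \cite{Bro}, and in general we are given neither a bimodule nor any compatibility with triangles. Here we use the second idea. In Section 5 we grade the images of the simple modules, propagate the grading along approximation triangles, and conclude that connected gradings by locally indicable groups pass across arbitrary stable equivalences between trivial extensions of triangular algebras. Rouquier \cite{Rou} has transferred $\Z$-gradings along stable equivalences of Morita type, and Le Meur \cite{LeM} has compared Galois coverings under tilting. Gradability of rigid modules is known for $\Z$ (see \cite{AO}) and is studied for free groups in \cite{PPW}. Our argument combines the deformation idea behind these results with a version of Howie's towers \cite{How}.

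Section 6 contains the reduction from the word problem, which uses Mihailova's subgroups of a product of free groups \cite{Mih}. Moving a pair of entries through a sequence is a device found in the work of Liberman and Teicher on Hurwitz equivalence \cite{LT}. Our final invariant is the one that makes the isomorphism problem for (free abelian)-by-free groups unsolvable \cite{Zim, Lev}.

We fix an arbitrary field $k$, with algebraic closure $\bar{k}$. Modules are right modules, maps are composed from right to left, and equivalences are $k$-linear. A {\it stable equivalence} is any equivalence $\stmod A' \rightarrow \stmod A$. We call a finite-dimensional algebra $\Lambda$ {\it triangular} if it comes with orthogonal idempotents $e_1, \ldots, e_r$ of sum $1$ such that $e_i \Lambda e_i = k$ and $e_i \Lambda e_j = 0$ for $i<j$. Its trivial extension $T(\Lambda) = \Lambda \ltimes \Lambda^*$, where $\Lambda^* = \Hom_k(\Lambda,k)$, is symmetric. The stable category of a symmetric algebra is triangulated with suspension $[1] = \Omega^{-1}$, and it satisfies the Auslander--Reiten duality $\stHom(X,Y)^* \cong \stHom(Y, \Omega X)$. We refer to \cite{LS} for standard facts from combinatorial group theory.

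\section{Two tilting mutations and their effect on gradings}

Let $\Lambda$ be triangular and let $\Pi$ be a group. A {\it $\Pi$-grading} is a decomposition $\Lambda = \bigoplus_{g \in \Pi} \Lambda_g$ with $\Lambda_g \Lambda_h \subseteq \Lambda_{gh}$ and all $e_i \in \Lambda_1$. Its {\it covering graph} has vertex set $\Pi \times \{1, \ldots, r\}$, with $(g,i)$ joined to $(gh,j)$ whenever $e_i \Lambda_h e_j \neq 0$. The grading is {\it connected} if this graph is connected, in which case the degrees that occur generate $\Pi$. Given elements $t_i \in \Pi$, we may {\it regrade} $\Lambda$ by giving $e_i \Lambda_h e_j$ the degree $t_i h t_j^{-1}$. This preserves connectedness.

Let $C = k \times k$, with primitive idempotents $a$ and $b$, and set
$$E = \begin{pmatrix} k & 0 & 0 \\ C & k & 0 \\ C & C & k \end{pmatrix}.$$
This is Bondal's algebra, as studied in \cite{Kuz}. For $i>j$ we write $a_{ij}, b_{ij}$ for the copies of $a,b$ in $e_iEe_j$, and we put $P_i = e_iE$. For $i = 1,2$, define $N_i$ by the exact sequence
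$$0 \rightarrow P_i \longrightarrow P_{i+1}^2 \longrightarrow N_i \rightarrow 0,$$
where the first map has components $a_{i+1,i}$ and $-b_{i+1,i}$. Thus $N_i$ has two generators $u,v \in N_ie_{i+1}$ and one relation $u a_{i+1,i} = v b_{i+1,i}$. The first map is a minimal left approximation by the other indecomposable projectives. Hence the left mutations of $E$ at $1$ and at $2$ are
$$Y_1 = P_2 \oplus N_1 \oplus P_3 \quad \mbox{and} \quad Y_2 = P_1 \oplus P_3 \oplus N_2.$$

\begin{lemma} Each $Y_i$ is a tilting module with $\End_E(Y_i) \cong E$, where $e_1,e_2,e_3$ correspond to the summands in the order listed.
\end{lemma}

\noindent
{\it Proof.} For any module $Z$, the spaces $\Hom(N_i,Z)$ and $\Ext^1(N_i,Z)$ are the kernel and cokernel of
$$(Ze_{i+1})^2 \rightarrow Ze_i, \qquad (x,y) \mapsto xa_{i+1,i} - yb_{i+1,i}.$$
This map is onto for each summand $Z$ of $Y_i$, so $Y_i$ is a tilting module. Computing kernels gives $\End(N_i) = k$ and shows that there are no maps from a later summand to an earlier one. It also shows that $\Hom(N_1,P_3)$ has the basis $f : (u,v) \mapsto (0,a_{32})$ and $f' : (u,v) \mapsto (b_{32},0)$. Finally, $N_2e_1$ has the basis $va_{31}, ub_{31}$, while $ua_{31} = vb_{31} = 0$. The required isomorphisms are therefore given by the following table.
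$$\begin{array}{c|cccccc}
 & a_{21} & b_{21} & a_{32} & b_{32} & a_{31} & b_{31} \\ \hline
Y_1 & v & u & f & f' & a_{32} & b_{32} \\
Y_2 & a_{31} & b_{31} & v & u & va_{31} & ub_{31}
\end{array}$$
$\Box$ \\

We regard $Y_1$ and $Y_2$ as $E$-bimodules by means of this table. In the bases of nonzero monomials their structure constants are $0$ and $1$, and do not depend on $k$. Now let $R = E \otimes E$, a triangular algebra of dimension $81$, and consider the $R$-bimodules
$$X_0 = R, \quad X_1 = Y_1 \otimes E, \quad X_2 = Y_2 \otimes E, \quad X_3 = E \otimes Y_1, \quad X_4 = E \otimes Y_2.$$
Each is a tilting module on either side, and each copy of $R$ is the endomorphism ring over the other. In particular, each defines an element of the group $\DPic(R)$ of invertible objects in the derived category of $R$-bimodules \cite{Ric3}.

Let $G = \Fr(x_1,x_2) \times \Fr(x_3,x_4)$ be a product of two free groups, and put $x_0 = 1$. Since $X_1,X_2$ commute with $X_3,X_4$, there is a homomorphism $G \rightarrow \DPic(R)$ sending $x_s$ to $X_s$. We also define $\rho : G \rightarrow \GL_2(\Z) \times \GL_2(\Z) \subset \GL_4(\Z)$ by sending $x_1, x_2$ to
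$$\begin{pmatrix} 1 & 0 \\ -1 & 1 \end{pmatrix}, \quad \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}$$
in the first factor, and $x_3,x_4$ to the same matrices in the second factor.

Let $L$ be a torsion-free abelian group. For $\alpha,\beta \in L$, the {\it normal grading} of $E$ of type $(\alpha,\beta)$ has $\deg a_{ij} = 0$, $\deg b_{21} = \alpha$ and $\deg b_{32} = \beta$. The tensor product of two of these is a normal grading of $R$, whose type we write as a column $\lambda \in L^4$. It is connected if and only if the entries of $\lambda$ generate $L$.

\begin{lemma} \begin{itemize}
\item[(1)] Every $L$-grading of $R$ is obtained by regrading a unique normal grading, and so has a well-defined type.
\item[(2)] Give the left and right copies of $R$ gradings of types $\lambda'$ and $\lambda$ respectively. Then $X_s$ can be made into a graded bimodule if and only if $\lambda' = \rho(x_s) \lambda$.
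\end{itemize}
\end{lemma}

\noindent
{\it Proof.} (1) We first show that $a_{21}$ and $b_{21}$ are homogeneous in any $L$-grading of $E$. This is clear unless $e_2Ee_1 = C$ has a homogeneous basis $c,c'$ with distinct degrees. If $c$ were invertible in $C$, it would give a homogeneous bijection $e_3Ee_2 \rightarrow e_3Ee_1$. Multiplication by $c'/c$ on $e_3Ee_1$ would then be homogeneous of nonzero degree, hence nilpotent, whereas $C$ is reduced. So neither $c$ nor $c'$ is invertible, and they are multiples of $a$ and $b$. The same argument applies to $e_3Ee_2$.

Applying this to the algebras $E \otimes e_j$ and $e_i \otimes E$, we see that all arrows of $R$ are homogeneous. The commutativity relations of the tensor product show that the differences $\deg b_{21} - \deg a_{21}$ and $\deg b_{32} - \deg a_{32}$ in $E \otimes e_j$ do not depend on $j$, and likewise in the other factor. They also allow us to regrade so that all $a$-arrows have degree $0$. The four differences are unchanged by regrading, and they form the type.

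(2) A regrading of either copy of $R$ can be absorbed by shifting the summands $eX_s$ or $X_se$, where $e$ runs through the given idempotents. Give $E$ the normal grading of type $(\alpha,\beta)$. We can grade $N_1$ with $\deg u - \deg v = \alpha$, and $N_2$ with $\deg u - \deg v = \beta$. By the table, the induced gradings on $\End(Y_1)$ and $\End(Y_2)$ have types $(\alpha, \beta - \alpha)$ and $(\alpha + \beta, \beta)$. This proves existence.

Conversely, each right module $eX_s$ has endomorphism ring $k$. Given two gradings on it, the homogeneous components of the identity map between them are endomorphisms, hence scalars, so the identity is homogeneous. Thus the grading of $eX_s$ is unique up to shift, and $\lambda$ determines $\lambda'$. $\Box$

\section{Ladder algebras}

Fix $n,m \geq 1$ and an array $s = (s_{ij})$ with entries in $\{0, \ldots, 4\}$, where $0 \leq i \leq n$ and $1 \leq j \leq 2m$. Row $i$ {\it spells} the element
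$$g_i = x_{s_{i1}} x_{s_{i2}}^{-1} x_{s_{i3}} \cdots x_{s_{i,2m}}^{-1} \in G.$$
We always assume that $g_0 = 1$, and we let $H(s)$ be the subgroup generated by the $g_i$. By inserting the letter $x_0$, any sequence of words $1, g_1, \ldots, g_n$ can be spelled by an array, for every sufficiently large $m$.

\begin{defin} The {\bf ladder algebra} $\Lambda(s)$ has orthogonal idempotents $\varepsilon_{ij}$ of sum $1$, for $0 \leq i \leq n$ and $0 \leq j \leq 2m$. Its nonzero components are
\begin{itemize}
\item[(L1)] the {\bf nodes} $\varepsilon_{ij} \Lambda \varepsilon_{ij} = R$;
\item[(L2)] the {\bf rail bimodules} $\varepsilon_{i'j} \Lambda \varepsilon_{ij} = R$, for $i<i'$ and $j \in \{0,2m\}$;
\item[(L3)] the {\bf rung bimodules} $\varepsilon_{i,j-1} \Lambda \varepsilon_{ij} = X_{s_{ij}}$ and $\varepsilon_{i,j+1} \Lambda \varepsilon_{ij} = X_{s_{i,j+1}}$, for odd $j$.
\end{itemize}
The nodes act through the bimodule structures, and composable rail bimodules multiply as in $R$. The product of a rung bimodule with a rung or rail bimodule, in either order, is zero.
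\end{defin}

Order the nodes by $i$, and for fixed $i$ list the odd $j$ before the even $j$, each in increasing order. This makes $\Lambda(s)$ triangular. Its structure constants, and those of its trivial extension, are $0$ and $1$. They do not depend on $k$ and can be computed from $s$.

Let $\lambda_0 \in (\Z^4)^4$ be the column whose entries are the standard basis of $\Z^4$. We define
$$\Pi(s) = \Z^4 \rtimes \Fr(t_1, \ldots, t_n), \qquad t_i^{-1} \lambda_0 t_i = \rho(g_i) \lambda_0,$$
with conjugation taken entrywise. Recall that a group is {\it locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. This holds for $\Pi(s)$, since a subgroup either lies in $\Z^4$ or has a nontrivial free quotient.

\begin{propos} \begin{itemize}
\item[(1)] The algebra $\Lambda(s)$ has a connected $\Pi(s)$-grading.
\item[(2)] Let $s'$ be an array of the same size as $s$, and assume $n>81$. If $\Lambda(s')$ has a connected $\Pi(s)$-grading, then $\rho(H(s'))$ and $\rho(H(s))$ are conjugate in $\GL_4(\Z)$.
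\end{itemize}
\end{propos}

\noindent
{\it Proof.} The nodes, joined by the rung bimodules and by the rail bimodules with $i' = i+1$, form a graph. For $1 \leq i \leq n$, call the bimodule between $(i,0)$ and $(i,1)$ the $i$th {\it closing} bimodule. Removing the closing bimodules leaves a spanning tree.

(1) Give normal $\Z^4$-gradings to the nodes, starting with type $\lambda_0$ at $(0,0)$ and proceeding along the tree according to Lemma 2.2(2). Since $g_0=1$, all nodes on both rails have type $\lambda_0$, and we grade the rail bimodules in the same way. The rung bimodules in the tree are graded by Lemma 2.2(2). The $i$th closing bimodule has a grading for which the left copy of $R$ is normally graded of type $\rho(g_i)\lambda_0 = t_i^{-1}\lambda_0 t_i$. Multiplying its degrees on the left by $t_i$ makes it compatible with the node $(i,0)$. This defines a $\Pi(s)$-grading.

Each node has a connected $\Z^4$-grading, so the part of the covering graph over a coset $\gamma \Z^4$ is connected. The $i$th closing bimodule joins it to the part over $\gamma t_i \Z^4$. Hence the grading is connected.

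(2) In each node $\nu$, choose nonzero homogeneous elements that join its nine idempotents in a tree, and regrade so that they have degree $1$. Let $\Phi_\nu$ be the group generated by the degrees occurring in $\nu$.

Consider a bimodule $X$ of type (L2) or (L3), with left node $\mu$ and right node $\nu$. Each right module $eX$ is indecomposable, so its degrees lie in a single coset $t_e\Phi_\nu$. Since $X$ is faithful on the left, a nonzero element of degree $d$ in $e'Re$ forces $d\,t_e\Phi_\nu = t_{e'}\Phi_\nu$. The elements of degree $1$ chosen above show that all these cosets equal a single coset $t\Phi_\nu$, and then $t^{-1}\Phi_\mu t \subseteq \Phi_\nu$. The same argument on the other side gives the reverse inclusion. Thus the degrees of $X$ lie in $t\Phi_\nu = \Phi_\mu t$.

We now regrade whole nodes along the spanning tree so that $t=1$ on each of its edges. All the $\Phi_\nu$ become a single group $\Phi$, generated by at most $81$ elements. The degrees of the $i$th closing bimodule lie in a coset $u_i\Phi = \Phi u_i$. All other degrees lie in $\Phi$, because the longer rail bimodules are products of the short ones. By connectedness, $\Pi(s)$ is generated by $\Phi$ and $u_1, \ldots, u_n$, and so $\Phi$ is normal.

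A nontrivial finitely generated normal subgroup of $\Fr(t_1, \ldots, t_n)$ has finite index, and therefore has rank at least $n>81$. Hence $\Phi \subseteq \Z^4$. The images of the $n$ elements $u_i$ now generate this free group, so they form a basis of it. It follows that $\langle u_1, \ldots, u_n \rangle$ meets $\Z^4$ trivially, and that $\Phi = \Z^4$.

Every node is thus graded by $\Z^4$, with a type whose entries form a basis. Write $g'_i$ for the elements spelled by $s'$. By Lemma 2.2(2) and $g'_0=1$, all nodes on the rails have the same type $\lambda = c\lambda_0$, where $c \in \GL_4(\Z)$. Multiply the degrees of the $i$th closing bimodule on the left by $u_i^{-1}$, and apply Lemma 2.2(2) along the $i$th rung. We obtain
$$u_i^{-1} \lambda u_i = \rho(g'_i) \lambda.$$
So the automorphisms of $\Z^4$ induced by conjugation in $\Pi(s)$ have the set of matrices $\rho(H(s'))$ in the basis $\lambda$. In the basis $\lambda_0$ they have the set of matrices $\rho(H(s))$. Therefore $\rho(H(s')) = c\,\rho(H(s))\,c^{-1}$. $\Box$

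\section{Mutations of ladder algebras}

We next construct equivalences between ladder algebras. The intermediate steps may have cohomology in several degrees, so we work with dg algebras \cite{Kel}. Let $\Sigma$ be a finite set, whose elements we call {\it sheets}, and let $B$ be the product of copies of $R$ indexed by $\Sigma$.

Let $M_1, \ldots, M_r$ be complexes of $R$-$B$-bimodules, chosen to be homotopically projective over $B$. We define $\Gamma(M_1, \ldots, M_r)$ to be the lower triangular dg matrix algebra with diagonal entries $R$ and with $(j,i)$-entry $\Hom^\bullet_B(M_i,M_j)$ for $i<j$. Up to quasi-isomorphism, it depends only on the classes of the $M_i$ in the derived category of bimodules. Indeed, given a quasi-isomorphism $f : M_i \rightarrow M'_i$, form the algebra that uses maps into $M_i$ and maps out of $M'_i$, composed through $f$. It maps quasi-isomorphically to the algebras defined by $M_i$ and by $M'_i$.

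\begin{lemma} Let $\Gamma$ be a dg algebra, let $U$ be a dg $\Gamma$-$B$-bimodule, and put $\Theta = - \Lten_\Gamma U$. Suppose that $Z_1, \ldots, Z_r$ are dg $R$-$\Gamma$-bimodules such that
\begin{itemize}
\item[(i)] they form a set of compact generators of the derived category of $\Gamma$;
\item[(ii)] $R \rightarrow \RHom_\Gamma(Z_i,Z_i)$ is a quasi-isomorphism, and $\RHom_\Gamma(Z_j,Z_i) = 0$ for $i<j$;
\item[(iii)] $\RHom_\Gamma(Z_i,Z_j) \rightarrow \RHom_B(\Theta Z_i, \Theta Z_j)$ is a quasi-isomorphism for $i<j$.
\end{itemize}
Then $\Gamma$ is derived equivalent to $\Gamma(\Theta Z_1, \ldots, \Theta Z_r)$.
\end{lemma}

\noindent
{\it Proof.} Take $U$ and the $Z_i$ to be cofibrant bimodules. Let $\Gamma'$ be the lower triangular dg algebra with diagonal entries $R$ and with entries $\Hom^\bullet_\Gamma(Z_i,Z_j)$ below the diagonal. By (ii) it is quasi-isomorphic to $\End^\bullet_\Gamma(\bigoplus Z_i)$, which is derived equivalent to $\Gamma$ by (i) and \cite{Kel}. By (iii), tensoring with $U$ gives a quasi-isomorphism $\Gamma' \rightarrow \Gamma(\Theta Z_1, \ldots, \Theta Z_r)$. $\Box$ \\

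A complex $M$ of $R$-$B$-bimodules is a family $(M^\sigma)_{\sigma \in \Sigma}$ of complexes of $R$-bimodules. We call $M$ a {\it link} if two of its components are invertible and the others are zero. We then write $M = \{(\sigma,g),(\tau,h)\}$, where $g = M^\sigma$ and $h = M^\tau$ lie in $\DPic(R)$. These two pairs are the {\it ends} of $M$, and $g,h$ are their {\it labels}. A sequence of links is thus a graph on $\Sigma$ with ordered edges and labelled ends.

\begin{propos} The following operations on a sequence of links, and their inverses, preserve the derived equivalence class of $\Gamma(M_1, \ldots, M_r)$.
\begin{itemize}
\item[(M1)] Multiply both labels of one link on the left by an element of $\DPic(R)$.
\item[(M2)] Multiply all labels on one sheet on the right by an element of $\DPic(R)$.
\item[(M3)] Replace consecutive links $M,M'$ by $M'',M$. Here $M = \{(\sigma,g),(\tau,h)\}$, and $M''$ is obtained from $M'$ by the substitutions
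$$(\sigma,x) \mapsto (\tau, xg^{-1}h[1]), \qquad (\tau,y) \mapsto (\sigma, yh^{-1}g[1]),$$
ends on other sheets being unchanged.
\end{itemize}
\end{propos}

\noindent
{\it Proof.} Put $\Gamma = \Gamma(M_1, \ldots, M_r)$ and $U = \bigoplus M_i$. The rows $Z_i$ of $\Gamma$ satisfy the hypotheses of Lemma 4.1, with $\Theta Z_i = M_i$. These hypotheses persist if we tensor one $Z_i$ on the left with an invertible complex, or tensor $U$ on the right with an invertible complex of $B$-bimodules. This gives (M1) and (M2).

For (M3), let $Z,Z'$ be the rows corresponding to $M,M'$, and set
$$V = \RHom_\Gamma(Z,Z') = V_\sigma \oplus V_\tau, \qquad V_\sigma = M'^{\sigma} g^{-1}, \quad V_\tau = M'^{\tau} h^{-1}.$$
Here juxtaposition denotes the derived tensor product over $R$, and either summand may be zero. Define $Z''$ by the triangle of bimodules
$$V \Lten_R Z \longrightarrow Z' \longrightarrow Z'' \rightarrow,$$
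whose first map is evaluation, and replace $Z,Z'$ by $Z'',Z$.

Since $V$ is perfect over $R$, the first term lies in the thick subcategory generated by $Z$. Thus (i) still holds. By construction $\RHom(Z,Z'') = 0$. Together with $\RHom(Z',Z) = 0$, this gives
$$\RHom(Z'',Z'') \cong \RHom(Z',Z'') \cong \RHom(Z',Z') \cong R,$$
compatibly with the action of $R$. The rest of (ii), and (iii) for all pairs other than $(Z'',Z)$, follow from the triangle.

For the remaining pair, write $V^\vee = \RHom_R(V,R)$. Apply $\RHom_\Gamma(-,Z)$ to the triangle, and apply $\RHom_B(-,M)$ to its image under $\Theta$. As $\RHom(Z',Z) = 0$, condition (iii) amounts to the invertibility of
$$\RHom_B(M',M) \oplus V^\vee \longrightarrow \RHom_B(V \Lten_R M, M) = V^\vee \oplus V^\vee.$$
The two copies on the right correspond to the sheets $\sigma$ and $\tau$, and $V^\vee$ maps diagonally. The first summand maps isomorphically onto the sum of $V_\sigma^\vee$ in the first copy and $V_\tau^\vee$ in the second. This is complementary to the diagonal, so (iii) holds.

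It remains to identify $\Theta Z''$, the cone of the evaluation map $V \Lten_R M \rightarrow M'$. On the sheet $\sigma$ this map is
$$(1\ \ 0) : M'^{\sigma} \oplus M'^{\tau}h^{-1}g \longrightarrow M'^{\sigma},$$
with cone $M'^{\tau}h^{-1}g[1]$. The sheet $\tau$ is symmetric, and on other sheets the source vanishes. Hence $\Theta Z'' \cong M''$. $\Box$ \\

Using (M3) and its inverse, any link can be moved unchanged to any position. The links that it passes have their ends slid along it. In particular, these operations preserve the connectedness of the underlying graph.

\begin{propos} Let $s$ and $s'$ be arrays of the same size which spell
$$(g_0, \ldots, g_{n-2}, x, x) \quad \mbox{and} \quad (g_0, \ldots, g_{n-2}, x', x').$$
Let $K \leq G \times G$ be generated by the pairs $(g_i,g_i^{-1})$ for $i \leq n-2$. If $x' = uxv^{-1}$ for some $(u,v) \in K$, then $\Lambda(s)$ and $\Lambda(s')$ are derived equivalent.
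\end{propos}

\noindent
{\it Proof.} We first express a ladder algebra in terms of links. Take two sheets $p,q$, together with auxiliary sheets $\sigma_{ij}$ for $0 \leq i \leq n$ and $1 \leq j \leq 2m$. Put $\sigma_{i0} = p$, $\sigma_{i,2m+1} = q$ and $s_{i0} = s_{i,2m+1} = 0$. To the node $(i,j)$ we assign the link
$$M_{ij} = \left\{ \begin{array}{ll} \{(\sigma_{ij},1), (\sigma_{i,j+1},1)\}, & j \mbox{ odd}, \\[1mm] \{(\sigma_{ij},X_{s_{ij}}), (\sigma_{i,j+1},X_{s_{i,j+1}})\}, & j \mbox{ even}, \end{array} \right.$$
and we order the links as we ordered the nodes. Whenever two links share a sheet, the earlier one has label $1$ there. So the associated dg algebra has cohomology only in degree $0$, where it is $\Lambda(s)$. It is therefore quasi-isomorphic to $\Lambda(s)$.

Next we shorten the $i$th rung. Start with $c_i = M_{i0}$. For $j = 1, \ldots, 2m$ in turn, move $c_i$ unchanged until it is adjacent to $M_{ij}$, and then move $M_{ij}$ unchanged past $c_i$. At the start of stage $j$ the link $c_i$ joins $p$ to $\sigma_{ij}$, so moving it does not alter any $M_{il}$ with $l>j$. The last move of that stage slides its second end to $\sigma_{i,j+1}$. At the end we have
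$$c_i = \{(p,1), (q,g_i[\delta])\},$$
where $g_i$ now denotes the image in $\DPic(R)$ of the element spelled by row $i$. The integer $\delta$ depends only on $m$, and we remove it by (M2). We then move $c_0, \ldots, c_n$ unchanged to the front of the sequence.

Let $d_1, \ldots, d_N$ be the remaining links, where $N = 2m(n+1)$ is also the number of auxiliary sheets. Their underlying edges depend only on $n$ and $m$. The whole graph is still connected, so the $d_l$ form a tree once $p$ and $q$ are identified. Working outwards from this vertex, we use (M1), and (M2) on auxiliary sheets, to make all labels of the $d_l$ equal to $1$. Hence $\Lambda(s)$ is derived equivalent to $\Gamma(c_0, \ldots, c_n, d_1, \ldots, d_N)$, with links $d_l$ that depend only on $n$ and $m$.

Abbreviate $\{(p,1),(q,g)\}$ to $g$. On links of this form, (M3) followed by (M1) reads
$$(g,y) \mapsto (gy^{-1}g,\ g).$$
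Applying this rule twice gives the two moves
$$(y,y,g) \mapsto (g,y,y) \quad \mbox{and} \quad (g,y,y) \mapsto (gy^{-1}g,\ gy^{-1}g,\ g).$$
Thus a final pair $(y,y)$ can be brought next to any $g_i$ with $i \leq n-2$, replaced by two copies of $g_iy^{-1}g_i$, and returned to the end, with no change to the other links. Doing this first for $g_0 = 1$ and then for $g_i$ replaces $y$ by $g_iyg_i$. These substitutions generate the action of $K$ in the statement. $\Box$

\section{Gradings on systems of orthogonal bricks}

Let $A$ be a symmetric algebra. Objects $S_1, \ldots, S_r$ of $\stmod A$ are {\it orthogonal bricks} if $\stHom(S_i,S_j)$ is $k$ for $i=j$ and is zero otherwise. We say that $X$ has {\it length at most $\ell$} if $X = 0$, or if $\ell \geq 1$ and there is a triangle $X' \rightarrow X \rightarrow S_j \rightarrow$ with $X'$ of length at most $\ell-1$. By the octahedral axiom, the objects of finite length are closed under extensions. The $S_i$ form a {\it simple-minded system} \cite{KL, Dug2} if every object has finite length. Such a system is maximal, in the sense that every nonzero object has a nonzero map from some $S_j$ and a nonzero map to some $S_j$.

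We need two known facts, the second of which appears in \cite{RR, Dug2}. The {\it fibre} of a map is its cone shifted by $[-1]$.

\begin{lemma} \begin{itemize}
\item[(1)] A stable equivalence between symmetric algebras commutes with $\Omega$ on objects. Up to isomorphism, it preserves the cone of a nonzero map with indecomposable source, and the fibre of a nonzero map with indecomposable target, together with their canonical maps from the target and to the source respectively.
\item[(2)] If $X$ has length at most $\ell$, then the fibre of any nonzero map $f: X \rightarrow S_i$ has length at most $\ell-1$.
\end{itemize}
\end{lemma}

\noindent
{\it Proof.} (1) The object $\Omega X$ represents the functor $\stHom(X,-)^*$, which gives the first claim. Now let $X \stackrel{f}{\rightarrow} Y \stackrel{g}{\rightarrow} Z \stackrel{h}{\rightarrow} X[1]$ be a triangle with $X$ indecomposable and $f \neq 0$. Then $h$ is not a split epimorphism, so it is a radical map. If $ug = g$, then $u-1$ factors through $h$, and so $u$ is invertible. Thus $g$ is a left minimal weak cokernel of $f$. This determines $g$ up to isomorphism using only the additive structure. The statement on fibres is dual.

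(2) Take a triangle $X' \rightarrow X \rightarrow S_j \rightarrow$ as in the definition. If $f$ vanishes on $X'$, it factors through an isomorphism $S_j \rightarrow S_i$, and its fibre is $X'$. Otherwise, by induction, the fibre of $f|_{X'}$ has length at most $\ell-2$. By the octahedral axiom, the fibre of $f$ is an extension of $S_j$ by that object. $\Box$ \\

From now on let $A = T(\Lambda)$, where $\Lambda$ is triangular and $\Pi$-graded. We grade $A$ by placing $(\Lambda_{g^{-1}})^*$ in degree $g$. A {\it graded module} is a module $X = \bigoplus X_g$ with $X_gA_h \subseteq X_{gh}$.

\begin{propos} Assume that $k$ is algebraically closed and that $\Pi$ is locally indicable. Let $S_1, \ldots, S_r$ be indecomposable modules forming a simple-minded system in $\stmod A$. Then every $S_i$ admits a grading.
\end{propos}

\noindent
{\it Proof.} For a right $\Pi$-set $W$, a $W$-grading of a module $X$ is a decomposition $X = \bigoplus_{w \in W} X_w$ with $X_wA_g \subseteq X_{wg}$. If $f : X \rightarrow X'$ is a module map between $W$-graded modules, then its {\it diagonal part}, formed from the components $X_w \rightarrow X'_w$, is again a module map. Every $W$-graded module is a quotient of a free module with homogeneous generators. Taking the diagonal part of a splitting, we see that a $W$-graded module is projective over $A$ if and only if it is projective in the category of $W$-graded modules.

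Let $X = S_i$. Among all gradings of $X$ by all $\Pi$-sets, including the grading by a point, choose one with the greatest number of nonzero components. Form a finite graph on its support, with an arrow $w \rightarrow wg$ labelled $g$ whenever $X_wA_g \neq 0$. This graph is connected because $X$ is indecomposable. Label each walk by the product of the labels of its arrows, inverted for arrows traversed backwards. Fix a vertex $w_0$, and let $L \leq \Pi$ be the group of labels of closed walks at $w_0$. It is finitely generated and fixes $w_0$.

For each vertex $w$, let $t_w$ be the label of a walk from $w_0$ to $w$, with $t_{w_0} = 1$. The cosets $Lt_w$ are distinct, and $Lt_wg = Lt_{wg}$ for each arrow. We may therefore assume that $W = L \backslash \Pi$ and $w = Lt_w$. It suffices to prove that $L=1$.

Suppose not, and choose a surjection $\varphi : L \rightarrow \Z$. Extend the $t_w$ to a full set of coset representatives, and put
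$$c(w,g) = \varphi(t_w\, g\, t_{wg}^{-1}).$$
Then $c(w,gh) = c(w,g) + c(wg,h)$. So for each $z \in k^\times$ the rule
$$x * a = z^{c(w,g)} xa \qquad (x \mbox{ of degree } w,\ a \in A_g)$$
defines an automorphism of the category of $W$-graded modules. Let $X^z$ be the image of $X$. Then $X^1 = X$, and no $X^z$ is projective.

We claim that $X \cong X^z$ as $W$-graded modules for some $z \neq 1$. The space $\Hom_A(S_j,X^z)$ is the kernel of a matrix over $k[z^{\pm 1}]$. Hence, for all but finitely many $z$, its dimension is at most its dimension at $z=1$. Its subspace $\mathcal{P}(S_j,X^z)$ of maps factoring through a projective is the image of $\Hom_A(I,X^z)$, where $I$ is the injective hull of $S_j$. Since $I$ is projective, $\Hom_A(I,X^z)$ is a sum of spaces $Xe_l$ which do not depend on $z$. Thus $\mathcal{P}(S_j,X^z)$ is the image of a matrix over $k[z^{\pm 1}]$, and for almost all $z$ its dimension is at least its dimension at $z=1$.

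It follows that, for almost all $z$, we have $\stHom(S_j,X^z) = 0$ for every $j \neq i$. Maximality of the system then forces $\stHom(X,X^z) \neq 0$, and so
$$\dim \Hom_A(X,X^z) \geq 1 + \dim \mathcal{P}(X,X) = \dim \End_A(X).$$
Over the principal ideal domain $k[z^{\pm 1}]$, the kernel of the matrix defining $\Hom_A(X,X^z)$ is a direct summand. Its rank is at least $\dim \End_A(X)$, so it specializes onto $\End_A(X)$ at $z=1$. Hence the identity of $X$ extends to a family of module maps $X \rightarrow X^z$ with Laurent polynomial entries. Their diagonal parts are invertible for almost all $z$, which proves the claim.

Fix such a $z \neq 1$ and a graded isomorphism $f : X \rightarrow X^z$. Let $X_{w,\mu}$ be the generalized $\mu$-eigenspace of $f$ on $X_w$. From $f(xa) = z^{c(w,g)}f(x)a$ we obtain
$$X_{w,\mu} A_g \subseteq X_{wg,\, z^{c(w,g)}\mu}.$$
This is a grading of $X$ by the $\Pi$-set $W \times k^\times$, with action $(w,\mu)g = (wg, z^{c(w,g)}\mu)$. By the choice of the original grading, $f$ has only one eigenvalue $\mu_w$ on each nonzero $X_w$. Then $\mu_{wg} = z^{c(w,g)}\mu_w$ along every arrow. Following a closed walk whose label is sent to $1$ by $\varphi$ gives $z=1$, a contradiction. $\Box$ \\

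A map $X \rightarrow Y$ of graded modules has degree $g$ if it sends each $X_h$ into $Y_{gh}$. This grades $\Hom_A(X,Y)$ and $\stHom(X,Y)$, compatibly with composition. The graded modules and the degree-preserving stable maps form a triangulated category $\mathcal{C}$. The group $\Pi$ acts on it by shifting degrees on the left, and the forgetful functor to $\stmod A$ is exact. The symmetrizing form of $A$ vanishes on $A_g$ for $g \neq 1$, so Auslander--Reiten duality holds in $\mathcal{C}$ without a degree shift. In particular,
\begin{equation} \tag{$*$} \mathcal{C}(X,\Omega X) \neq 0 \quad \mbox{for every nonzero } X \in \mathcal{C}. \end{equation}

\begin{therm} Let $\Lambda$ and $\Lambda'$ be triangular algebras over any field $k$, and suppose that $\Lambda$ has a connected grading by a locally indicable group $\Pi$. If $T(\Lambda)$ and $T(\Lambda')$ are stably equivalent, then $\Lambda' \otimes \bar{k}$ has a connected $\Pi$-grading.
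\end{therm}

\noindent
{\it Proof.} Put $A = T(\Lambda)$ and $A' = T(\Lambda')$, and let $F : \stmod A' \rightarrow \stmod A$ be an equivalence.

\vspace{2mm}
\noindent
{\it Step 1: recovering $\Lambda'$ from the images of the simples.} The natural functor $\rmod \Lambda' \rightarrow \stmod A'$ is fully faithful. Indeed, a map from a $\Lambda'$-module to $A'$ has image in the annihilator of $\Lambda'^*$. This annihilator is $\Lambda'^*$ itself, which is killed by every map from $A'$ to a $\Lambda'$-module.

Let $P'_i = e_i\Lambda'$, with simple top $S'_i$. Set
$$S_i = F(S'_i), \qquad Q_i = F(P'_i), \qquad Q = \bigoplus Q_i, \qquad \Psi = \stHom(Q,-).$$
We identify $\stEnd(Q)$ with $\Lambda'$. Then $\Psi F$ is isomorphic to the identity on $\rmod \Lambda'$. Let $K_i$ be the fibre of the nonzero map $Q_i \rightarrow S_i$, which is unique up to a scalar. We claim the following.
\begin{itemize}
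\item[(a)] The $S_i$ form a simple-minded system.
\item[(b)] Each $Q_i$ is obtained from $S_i$ in finitely many steps. Each step replaces an object $U$ by the cone of a map $\Omega U \rightarrow S_j^d$ whose components form a basis of $\stHom(\Omega U,S_j)$.
\item[(c)] We have $\Psi(S_i) \cong S'_i$ and $\Psi(\Omega Q_i) \cong e_i\Lambda'^*$, and the map $\Psi(K_i) \rightarrow \Psi(Q_i) = P'_i$ is injective. Moreover, $\Psi$ is injective on $\stHom(\Omega Q_i,S_j)$ and on $\stHom(K_i,S_j)$.
\end{itemize}

A nonzero $A'$-module without projective summands has a stably nonzero map onto a simple module, and the kernel has smaller dimension. So (a) follows from Lemma 5.1(1) by induction. The same lemma gives $\Omega Q_i \cong F(e_i\Lambda'^*)$ and identifies $K_i \rightarrow Q_i$ with the image of $\mathrm{rad}\, P'_i \rightarrow P'_i$. Since these are $\Lambda'$-modules, (c) follows.

For (b), let $U_j$ be the quotient of $P'_i$ by the submodule $\sum_{l<j} P'_ie_l$. Then $U_i = S'_i$ and $U_1 = P'_i$, and for $j<i$ there is an exact sequence
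$$0 \rightarrow (S'_j)^d \longrightarrow U_j \longrightarrow U_{j+1} \rightarrow 0, \qquad d = \dim P'_ie_j.$$
Computing with the projective cover $P'_i \rightarrow U_{j+1}$ shows that the $d$ components of this extension form a basis of $\Ext^1_{\Lambda'}(U_{j+1},S'_j)$. They also form a basis of $\Ext^1_{A'}(U_{j+1},S'_j)$. To see this, let $V$ be the middle term of an extension over $A'$. Then $V\Lambda'^* \subseteq S'_j = Ve_j$. On the other hand, $e_l\Lambda'^*e_j = 0$ for $l>j$, we have $Ve_l = 0$ for $l<j$, and $Ve_j$ is killed by $\Lambda'^*$. Hence $V\Lambda'^* = 0$. Lemma 5.1(1) now gives (b).

Properties (a)--(c) and the identity $\stEnd(Q) = \Lambda'$ survive extension of scalars. For (a), note that the simple $A \otimes \bar{k}$-modules are defined over $k$. They therefore have finite length, and hence so do all modules. We make no further use of $F$, so we may now assume that $k = \bar{k}$.

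\vspace{2mm}
\noindent
{\it Step 2: grading $\Lambda'$.} By Proposition 5.2 we can represent the $S_i$ by graded modules. Choosing homogeneous bases in (b), we can do the same for the $Q_i$. This puts a $\Pi$-grading on $\Lambda' = \stEnd(Q)$, and $\Psi$ takes $\mathcal{C}$ to graded $\Lambda'$-modules. The {\it support} of a graded $\Lambda'$-module $N$ is the set of vertices $(g,i)$ of the covering graph with $N_ge_i \neq 0$. If $N$ is indecomposable, its support lies in a single component. Let $S_{g,i}$ be the degree shift of $S_i$ whose image under $\Psi$ is supported at $(g,i)$. These objects are orthogonal bricks in $\mathcal{C}$.

We claim that $(g,i)$ and $(h,j)$ lie in the same component whenever there is a nonzero map $\xi : \Omega S_{g,i} \rightarrow S_{h,j}$ in $\mathcal{C}$. After a shift we may assume $g=1$. There is then a triangle
$$\Omega Q_i \longrightarrow \Omega S_{1,i} \longrightarrow K_i \longrightarrow Q_i$$
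in $\mathcal{C}$. Either $\xi$ is nonzero on $\Omega Q_i$, or it factors through $K_i$. By (c), the vertex $(h,j)$ therefore lies in the support of $\Psi(\Omega Q_i)$ or of $\Psi(K_i) \subseteq \Psi(Q_i)$. The modules $\Psi(Q_i)$ and $\Psi(\Omega Q_i)$ are indecomposable. Both have $(1,i)$ in their support, the latter by $(*)$. This proves the claim.

\vspace{2mm}
\noindent
{\it Step 3: connectedness.} Every nonzero object of $\mathcal{C}$ has a nonzero homogeneous stable map to some $S_i$, and hence a nonzero map in $\mathcal{C}$ to some $S_{g,i}$. By Lemma 5.1(2) and induction on ungraded length, every object of $\mathcal{C}$ is an iterated extension of the $S_{g,i}$.

For a component $\kappa$ of the covering graph of $\Lambda'$, let $\mathcal{C}_\kappa$ be the extension closure of the $S_{g,i}$ with $(g,i) \in \kappa$. By orthogonality and Step 2,
$$\mathcal{C}(\mathcal{C}_\kappa, \mathcal{C}_{\kappa'}) = 0 = \mathcal{C}(\mathcal{C}_\kappa, \mathcal{C}_{\kappa'}[1]) \qquad \mbox{for } \kappa \neq \kappa'.$$
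Induction on the number of extensions shows that every object is a direct sum of objects from the various $\mathcal{C}_\kappa$. So each indecomposable object lies in exactly one $\mathcal{C}_\kappa$, and two indecomposables joined by a nonzero map lie in the same one.

Consider the simple graded $A$-modules, none of which is projective. If $V$ and $V'$ are two of them with a nonzero graded extension of $V$ by $V'$, then $\mathcal{C}(\Omega V,V') \neq 0$. Also $\mathcal{C}(V,\Omega V) \neq 0$ by $(*)$. Hence $V$ and $V'$ lie in the same $\mathcal{C}_\kappa$. It follows that all composition factors of an indecomposable graded projective lie in the same $\mathcal{C}_\kappa$. Since the grading of $\Lambda$ is connected, a single $\mathcal{C}_\kappa$ contains all the simple graded modules, and so equals $\mathcal{C}$. Thus $\kappa$ is the only component. $\Box$

\section{The main theorem and applications}

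By the theorem of Novikov and Boone, we may fix a finitely presented group $G_0$ with unsolvable word problem.

\begin{therm} There is an algorithm which assigns to each word $w$ in the generators of $G_0$ two multiplication tables, with structure constants $0$ and $1$, having the following property. Over every field $k$ they define indecomposable symmetric algebras $A_w$ and $A'_w$, and the following are equivalent.
\begin{itemize}
\item[(1)] $w=1$ in $G_0$.
\item[(2)] $A_w$ and $A'_w$ are stably equivalent of Morita type.
\item[(3)] $\stmod A_w$ and $\stmod A'_w$ are equivalent as triangulated categories.
\item[(4)] $A_w$ and $A'_w$ are stably equivalent.
\end{itemize}
\end{therm}

\noindent
{\it Proof.} By the theorem of Higman, Neumann and Neumann, the free product $G_0 * \langle t \rangle$ embeds in a finitely presented group $\Fr/N$, where $\Fr = \Fr(x,y)$ is free of rank two. Here $N \neq 1$ is the normal closure of finitely many words $r_j$. Fix words in $\Fr$ representing $t$ and the generators of $G_0$, so that we may regard $t$ and $w$ as elements of $\Fr$. The commutator $[w,t]$ lies in $N$ if and only if $w=1$ in $G_0$.

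We identify $\Fr \times \Fr$ with the subgroup $\langle x_1^2,x_2^2 \rangle \times \langle x_3^2,x_4^2 \rangle$ of $G$. By Sanov's theorem \cite{San}, the squares of the two elementary matrices in Section 2 freely generate a subgroup of index $12$ in $\mathrm{SL}_2(\Z)$. Thus $\rho$ embeds $\Fr \times \Fr$ with finite index in $\GL_2(\Z) \times \GL_2(\Z)$. Mihailova's subgroup
$$H = \{(f,f') \in \Fr \times \Fr \mid fN = f'N\}$$
is generated by $(x,x)$, $(y,y)$ and the $(r_j,1)$.

Choose a list $g_0 = 1, g_1, \ldots, g_{n-2}$ of elements of $H$, with $n>81$, which contains these generators and all products of two of them. Put $z = ([w,t],1)$. Compute arrays $s$ and $s'$ of the same size which spell
$$(g_0, \ldots, g_{n-2},1,1) \quad \mbox{and} \quad (g_0, \ldots, g_{n-2},z,z),$$
and set $A_w = T(\Lambda(s))$ and $A'_w = T(\Lambda(s'))$. Then $H(s) = H$, while $H' := H(s')$ is generated by $H$ and $z$. The implications $(2) \Rightarrow (3) \Rightarrow (4)$ are immediate.

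$(1) \Rightarrow (2)$. Let $K$ be as in Proposition 4.3. Its first projection is $H$, so $J = \{u \mid (u,1) \in K\}$ is a normal subgroup of $H$. If $g,h$ are two of the chosen generators of $H$, then $K$ contains
$$(g,g^{-1})\,(h,h^{-1})\,(hg,(hg)^{-1})^{-1} = (ghg^{-1}h^{-1},1).$$
Hence $J$ contains $[H,H]$. If $w=1$ in $G_0$, then $(w,1) \in H$, and so $z = [(w,1),(t,t)] \in J$. By Proposition 4.3, the algebras $\Lambda(s)$ and $\Lambda(s')$ are derived equivalent. Rickard has shown that derived equivalent algebras have derived equivalent trivial extensions \cite[Theorem 3.1]{Ric2}, and that derived equivalent self-injective algebras are stably equivalent of Morita type \cite[Corollary 5.5]{Ric3}. This gives (2).

$(4) \Rightarrow (1)$. By Proposition 3.2(1) and Theorem 5.3, the algebra $\Lambda(s') \otimes \bar{k}$ has a connected $\Pi(s)$-grading. Identify $H$ and $H'$ with their images under $\rho$. Proposition 3.2(2), applied over $\bar{k}$, gives $H' = cHc^{-1}$ for some $c \in \GL_4(\Z)$.

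The $\mathbb{Q}$-span of $H$ is a subalgebra of $M_2(\mathbb{Q}) \times M_2(\mathbb{Q})$. It contains the diagonal copy of $M_2(\mathbb{Q})$ and, since $N \neq 1$, a nonzero element of the first factor. So it is the whole product, and the same holds for $H'$. Consequently $c$ normalizes this algebra and permutes its two primitive central idempotents. In other words, $c$ lies in the wreath product $\GL_2(\Z) \wr \Z/2$. The subgroup $\Fr \times \Fr$ has finite index there, so $c^e = (f,f') \in \Fr \times \Fr$ for some $e \geq 1$.

From $H \subseteq H' = cHc^{-1}$ we get $H' \subseteq c^eHc^{-e}$. Therefore $c^{-e}zc^e = (f^{-1}[w,t]f,1)$ lies in $H$. As $N$ is normal, $[w,t] \in N$, and so $w=1$ in $G_0$. $\Box$ \\

The singularity category of a self-injective algebra is its stable category \cite[Theorem 2.1]{Ric2}, so condition (3) is singular equivalence. We obtain the following consequences.

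\begin{coro} Fix a field $k$, and consider finite-dimensional symmetric $k$-algebras given by multiplication tables with entries $0$ and $1$.
\begin{itemize}
\item[(1)] Stable equivalence, stable equivalence of Morita type and singular equivalence are all undecidable. In fact, for each of these relations the set of inequivalent pairs is not recursively enumerable.
\item[(2)] If $k$ is finite, there is no computable function $f$ with the following property: whenever two such algebras of dimension at most $d$ are stably equivalent of Morita type, some pair of bimodules of dimension at most $f(d)$ induces such an equivalence.
\end{itemize}
\end{coro}

\noindent
{\it Proof.} (1) The words equal to $1$ in $G_0$ form a recursively enumerable set which is not recursive. Its complement is thus not recursively enumerable, and Theorem 6.1 applies.

(2) Over a finite field one can list all pairs of bimodules of bounded dimension and test whether each pair induces a stable equivalence of Morita type. Such a function $f$ would therefore contradict (1). $\Box$ \\

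\noindent
{\it Remarks.} (1) By the first part of the corollary, no effectively given sequence of computable invariants, even an infinite one, separates all stably inequivalent symmetric algebras.

(2) Over a prime field every equivalence of additive categories is linear. So for $k = \mathbb{F}_p$ the theorem concerns finite rings and arbitrary equivalences between their stable categories.

(3) Both $A_w$ and $A'_w$ have $9(n+1)(2m+1)$ simple modules. Our results thus have no bearing on the Auslander--Reiten conjecture about the number of non-projective simples.

\end{document}
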